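\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\title{Geodesic flows with smooth Green bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed Riemannian manifold without conjugate points, whose Green bundles are smooth and are transverse at one vector, is locally symmetric of negative curvature. This removes the Anosov hypothesis from the rigidity theorem of Benoist--Foulon--Labourie and Besson--Courtois--Gallot. It implies that a closed manifold of nonpositive curvature with a smooth horospherical foliation is flat or locally symmetric of rank one.
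\end{abstract}

\section{Introduction}

A recurring theme in the study of geodesic flows is that their invariant foliations have little regularity, unless the metric is locally symmetric. In negative curvature this is a theorem. After the work of Ghys \cite{Gh} and Hurder--Katok \cite{HK} on surfaces, and of Kanai \cite{Ka} and Feres--Katok \cite{FK} in higher dimensions, Benoist, Foulon and Labourie classified in \cite{BFL} the contact Anosov flows with smooth stable and unstable distributions. Together with the work of Besson, Courtois and Gallot \cite{BCG}, this shows that a closed negatively curved manifold with a smooth horospherical foliation is locally symmetric.

Horospheres exist in nonpositive curvature too, and the stable and unstable distributions make sense on any manifold without conjugate points, where they are called the Green bundles. One may ask whether their smoothness still forces the metric to be locally symmetric. For surfaces the answer is positive, by a theorem of Gomes and Ruggiero \cite{GR}. In higher dimensions it was known, as far as we are aware, only for Anosov geodesic flows, even in nonpositive curvature. The difficulty is that the two bundles may meet. The invariant connection on which the classification rests is then defined only on a non-compact open set, where there is no uniform hyperbolicity.

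We show that if this open set is not empty, then it is everything. For this we transfer the local symmetries of the connection to the sphere at infinity, where the triangle inequality imposes strong restrictions on them.

\subsection{Manifolds with smooth Green bundles}

Throughout the paper, smooth means $C^\infty$, and $M$ is a closed connected smooth Riemannian manifold of dimension $n\geq 2$, with unit tangent bundle $SM$. If $M$ has no conjugate points, its \emph{stable Green bundle} $E^s\subset T(SM)$ is the limit, as $T\to+\infty$, of the spaces of orthogonal Jacobi fields vanishing at time $T$. The \emph{unstable Green bundle} $E^u$ is obtained as $T\to-\infty$. They are exchanged by $v\mapsto -v$, so that one is smooth if and only if the other is. Our main result is the following.

\begin{thm}\label{thm:main}
Let $M$ be a closed manifold without conjugate points whose Green bundles are smooth. If $E^s_v\cap E^u_v=\{0\}$ for one vector $v\in SM$, then $M$ is a locally symmetric space of negative curvature.
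\end{thm}

The last hypothesis holds for instance if $M$ has one hyperbolic closed geodesic. In two important classes of manifolds we can dispense with it, and the question above has a complete answer.

\begin{cor}\label{cor:focal}
Let $M$ be a closed manifold of nonpositive curvature, or more generally without focal points. Its Green bundles are smooth if and only if:
\begin{enumerate}
\item either $M$ is flat,
\item or $M$ is a locally symmetric space of negative curvature.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:hyp}
Let $M$ be a closed manifold without conjugate points whose fundamental group is Gromov hyperbolic. If its Green bundles are smooth, then $M$ is a locally symmetric space of negative curvature.
\end{cor}

We do not settle the remaining case, that of a manifold with focal points whose Green bundles are smooth and nowhere transverse.

\subsection{Non-uniformly hyperbolic geodesic flows}

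The same proof gives a statement with no assumption on the curvature or on conjugate points.

\begin{thm}\label{thm:nuh}
Let $M$ be a closed Riemannian manifold of dimension $n$, whose geodesic flow has $n-1$ negative Lyapunov exponents at almost every point for the Liouville measure. If the stable Oseledets bundle coincides almost everywhere with a smooth subbundle of $T(SM)$, then $M$ is a locally symmetric space of negative curvature.
\end{thm}

\subsection{Relations to other results}

What we prove is that the geodesic flow is Anosov. The conclusion then comes from \cite{BFL} and \cite{BCG}. Our proof also follows the general plan of \cite{BFL}: obtain local homogeneity from Kanai's connection and Gromov's theory of rigid structures \cite{Gro}, study the Lie algebra of Killing fields, and prove completeness. In \cite{BFL} the last two steps use compactness and uniform hyperbolicity. The arguments which replace them here, in Propositions \ref{prop:semisimple} and \ref{prop:all}, are the main new ingredients. The use of Poincar\'e recurrence instead of the Anosov property to show that local invariants are constant appears, for contact three-manifolds, in the work of Falbel, Mion-Mouton and Veloso \cite{FMV}.

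In general the Green bundles need not even be continuous \cite{BBB}. They are continuous in the absence of focal points \cite{Es}, and their H\"older regularity on surfaces of nonpositive curvature is studied in \cite{GW}. In strictly negative curvature, rigidity requires less than $C^\infty$: Hamenst\"adt \cite{Ha} proved that a $C^2$ splitting implies that the Liouville measure has maximal entropy, and the recent preprint \cite{OA} deduces local symmetry from the latter property. These two results assume negative curvature, and do not apply in our setting.

Finally, uniform hyperbolicity has been deduced from a different hypothesis, that of harmonicity. Knieper \cite{Kn} did this in the two classes of Corollaries \ref{cor:focal} and \ref{cor:hyp}, and Wan \cite{Wan} recently treated all non-flat closed harmonic manifolds with infinite fundamental group. We assume nothing about the mean curvature of spheres or horospheres.

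\subsection*{Organization of the paper}

In section \ref{sec:structures} we define horospherical structures and state Theorem \ref{thm:general}, from which we deduce all the results above. Section \ref{sec:tools} contains the tools: affine coordinates on horospheres, their behaviour at recurrent vectors, and a Cartan connection. Theorem \ref{thm:general} is proved in section \ref{sec:proof}. The appendix deals with manifolds of higher rank.

\section{Horospherical structures}\label{sec:structures}

We write $m=n-1$. We denote by $X$ the universal cover of $M$, by $\Gamma$ the group of deck transformations, and by $\pi\colon SX\to X$ the projection. The geodesic with initial vector $v$ is $c_v$, the geodesic flow is $(\varphi^t)$, and its generator $Z$ is the Reeb field of the contact form $\theta_v=\langle v,d\pi(\cdot)\rangle$. The flip $\iota(v)=-v$ satisfies $\iota^*\theta=-\theta$. As usual, $\ker\theta_v$ is identified with the space $v^\perp\oplus v^\perp$ of initial conditions $(J(0),J'(0))$ of orthogonal Jacobi fields. Tensors along a geodesic are written in a parallel orthonormal frame, and $*$ denotes the transpose.

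\begin{dfn}
A \emph{horospherical structure} on $M$ is a smooth foliation of $SM$ by leaves of dimension $n$, transverse to the fibers of $SM\to M$, on which $d\theta$ vanishes.
\end{dfn}

The tangent spaces of the leaves are maximal isotropic for $d\theta$. They therefore have the form $E^s\oplus\R Z$, where $E^s$ is a flow-invariant Lagrangian subbundle of $\ker\theta$. We put $E^u=d\iota(E^s)$. Then $E^s_v$ and $E^u_v$ are the graphs of symmetric endomorphisms $S(v)$ and $U(v)=-S(-v)$ of $v^\perp$. We define
\[
D=U-S,\qquad O=\{v\in SX \mid D(v)\text{ is positive definite}\}.
\]
Note that $E^s_v\cap E^u_v$ is identified with $\ker D(v)$.

\begin{thm}\label{thm:general}
If $M$ has a horospherical structure for which $O\neq\emptyset$, then $M$ is a locally symmetric space of negative curvature.
\end{thm}

\subsection{The locally symmetric models}\label{sec:models}

On a locally symmetric space of nonpositive curvature, the stable Green bundle is the graph of $S(v)=-\sqrt{-R_v}$, where $R_v=R(\cdot,v)v$. It is smooth if $M$ is flat, and then $O=\emptyset$. It is also smooth if the curvature is negative, and then $O=SX$. Higher rank gives no further examples. Recall that $M$ has \emph{higher rank} if every geodesic carries a non-zero orthogonal parallel Jacobi field. The following fact is proved in the appendix.

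\begin{prop}\label{prop:rank}
A closed manifold without focal points, of higher rank and with smooth Green bundles, is flat.
\end{prop}

\subsection{The sphere at infinity}\label{sec:sphere}

Lift a horospherical structure to $SX$. Since the fibers of $\pi$ are compact, each leaf covers $X$, and is thus the graph of a unit vector field. Since $d\theta$ vanishes on the leaf, this field is $-\nabla b$ for a smooth function $b$ on $X$. Let $\B$ be the set of all these functions, and let $\partial=\B/\R$ be its quotient by the addition of constants.

For $x\in X$, the map $b\mapsto(-\nabla b(x),b(x))$ is a bijection from $\B$ to $S_xX\times\R$. It defines a smooth structure on $\B$ which is independent of $x$, and for which $(x,b)\mapsto b(x)$ is smooth. Hence $\partial$ is a sphere of dimension $m$, and $\B\to\partial$ is a principal $\R$-bundle. We denote by $\one$ the generator of the action of $\R$. The group $\Gamma$ acts smoothly on this bundle by $\gamma b=b\circ\gamma^{-1}$.

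For $v\in SX$, let $b_v\in\B$ be the function with $b_v(\pi v)=0$ and $\nabla b_v(\pi v)=-v$. We have $b_{\varphi^tv}=b_v+t$, and since $b_v$ is $1$-Lipschitz,
\begin{equation}\label{eq:lip}
|b_v(x)|\leq d(x,\pi v)\quad\text{for all }x\in X.
\end{equation}
In particular all geodesics of $X$ are minimizing. We will use the three submersions
\[
\beta(v)=b_v\in\B,\qquad \xi(v)=[b_v]\in\partial,\qquad \eta(v)=\xi(-v)\in\partial,
\]
whose differentials have kernels $E^s$, $E^s\oplus\R Z$ and $E^u\oplus\R Z$. Thus $(\beta,\eta)\colon O\to\B\times\partial$ is a local diffeomorphism. The \emph{horospheres} of $v$ are
\[
H^s(v)=\beta^{-1}(b_v),\qquad H^u(v)=\iota(H^s(-v)).
\]
They are connected, because the gradient flow of $b_v$ identifies $X$ with $b_v^{-1}(0)\times\R$.

\subsection{Green bundles}

Assume that $M$ has no conjugate points. Let $A$ and $J_T$ be the orthogonal Jacobi tensors along $c_v$ with $A(0)=0$, $A'(0)=I$, $J_T(0)=I$ and $J_T(T)=0$, and put $S_T(v)=J_T'(0)$. We recall the following classical facts (see \cite{Gre} and \cite[\S2]{Eb}).
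\begin{enumerate}
\item[(G1)] As $T\to+\infty$, the symmetric endomorphisms $S_T$ increase to a bounded limit $S$, whose graph is the stable Green bundle. This bundle is flow-invariant, $S(v)+S(-v)\leq0$, and $S-S_T=\int_T^\infty(A^*A)^{-1}dt$.
\item[(G2)] $A'A^{-1}$ is bounded, uniformly in $v$ and in $t\geq1$.
\item[(G3)] An orthogonal Jacobi field which is bounded for $t\geq0$ belongs to the stable Green bundle.
\end{enumerate}
If $S$ is continuous, then $S_T\to S$ uniformly on $SM$ by Dini's theorem. This is the source of the following standard lemma (compare \cite{Es}).

\begin{lemma}\label{lem:green}
If the stable Green bundle $E^s$ is smooth, then $E^s\oplus\R Z$ is tangent to a horospherical structure, and $b_v$ is the Busemann function of $c_v$.
\end{lemma}

\begin{proof}
Let $f_t=d(\cdot,c_v(t))-t$, and let $b=\lim f_t$ be the Busemann function. At a point $x$, put $w=-\nabla f_t(x)$ and $T=d(x,c_v(t))$. The Hessian of $f_t$ at $x$ kills $w$ and equals $-S_T(w)$ on $w^\perp$. These Hessians are locally bounded as $t\to\infty$, so $f_t\to b$ in $C^1_{loc}$. Since $S_T\to S$ uniformly, the convergence holds in $C^2_{loc}$, and the Hessian of $b$ is $-S(-\nabla b)$. The graph of $-\nabla b$ is therefore a $C^1$ integral manifold of $E^s\oplus\R Z$ through $v$. Hence this smooth distribution is integrable.
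\end{proof}

We now deduce the results of the introduction from Theorem \ref{thm:general}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For the structure of Lemma \ref{lem:green} we have $D\geq0$ by (G1). A vector where the Green bundles are transverse thus lifts to $O$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:focal}]
The converse implication was seen in paragraph \ref{sec:models}. Without focal points one has $S\leq0\leq U$, so a Jacobi field belonging to both Green bundles is parallel. Either Theorem \ref{thm:main} applies, or $M$ has higher rank and is flat by Proposition \ref{prop:rank}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
The integral $\int_T^\infty\|A^{-1}\|^2dt$ tends to $0$ uniformly in $v$, so by (G2) the same holds for $\|A(T)^{-1}\|$. This says that the differential of the radial projection $X\setminus\{x\}\to S_xX$ tends to $0$ at infinity. Two distinct rays from $x$ therefore cannot stay at bounded distance, and they have distinct endpoints in the Gromov boundary of $X$.

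The forward integral curves of $-\nabla b_v$ are limits of segments ending at $c_v(t)$, and so have the same endpoint as $c_v$. Hence $\xi(v)\mapsto c_v(+\infty)$ is a well-defined bijection from $\partial$ to the Gromov boundary. Any two distinct points of the latter are joined by a geodesic, so the image of $(\xi,\eta)\colon SX\to\partial\times\partial$ contains the complement of the diagonal. By Sard's theorem this map has rank $2m$ at some vector. At this vector $E^s\cap E^u=\{0\}$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nuh}]
Let $E$ be the smooth bundle. It is flow-invariant by continuity. Any continuous invariant covariant tensor of positive degree on $E$ vanishes, since $E$ is contracted almost everywhere. Applied to $\theta$ and $d\theta$, this shows that $E$ is Lagrangian in $\ker\theta$. Applied to the tensor $d\theta([Y_1,Y_2],Y_3)$, it shows that $E$ is integrable, and then so is $E\oplus\R Z$.

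By a theorem of Ma\~n\'e \cite{Ma}, a closed manifold whose geodesic flow preserves a continuous Lagrangian subbundle has no conjugate points. By (G3), $E$ is almost everywhere the stable Green bundle. As $S$ is bounded, $E$ is everywhere transverse to the vertical, and we obtain a horospherical structure. Almost everywhere, $d\iota(E)$ is the unstable Oseledets bundle, so that $D$ is invertible, and $D\geq0$ by (G1). Thus $O\neq\emptyset$.
\end{proof}

\section{Affine coordinates and a Cartan connection}\label{sec:tools}

From now on we fix a horospherical structure with $O\neq\emptyset$. A subset of $SX$ is called \emph{invariant} if it is preserved by $\Gamma$ and by the flow.

\subsection{Affine coordinates on horospheres}\label{sec:affine}

The leaves of a Lagrangian foliation are affine manifolds \cite{We}. In our case the coordinates are explicit. A tangent vector $\dot b\in T_b\B$ is a function on $X$, and differentiating $|\nabla b|^2=1$ shows that $\dot b$ is constant along the gradient lines of $b$. Consider the affine bundle
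\[
\A=\{\alpha\in T^*\B\mid \alpha(\one)=1\}
\]
over $\B$, with the restriction $\Theta$ of the tautological one-form of $T^*\B$. We define $p\colon SX\to\A$ by
\[
p(v)\in\A_{b_v},\qquad p(v)(\dot b)=\dot b(\pi v).
\]
Differentiating the identity $b_v(\pi v)=0$ gives $p^*\Theta=\theta$. Since $\theta$ is a contact form and $\dim\A=2m+1$, the map $p$ is a local diffeomorphism.

A local diffeomorphism or a vector field of $\B$ which preserves $\one$ has a cotangent lift to $\A$. This lift is defined on whole fibers, is affine on them, and preserves $\Theta$. The map $p$ is equivariant for the resulting action of $\Gamma\times\R$ on $\A$, with $\R$ acting on $SX$ by the geodesic flow.

For a local vector field $\bar Y$ of $\B$ commuting with $\one$, we call \emph{lift} of $\bar Y$ the pull-back by $p$ of its cotangent lift. Conversely, a germ $Y$ of vector field on $SX$ preserving $\theta$ and $E^s$ projects by $\beta$ to such a germ $\bar Y$, and $Y$ is the lift of $\bar Y$. Indeed their difference preserves $\theta$ and lies in $\ker\theta$, so it vanishes.

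\subsection{Recurrent vectors}

Let $J^s$ and $J^u$ be the Jacobi tensors along $c_v$ defined by $(J^s)'=SJ^s$, $(J^u)'=UJ^u$ and $J^s(0)=J^u(0)=I$. They describe $d\varphi^t$ on $E^s$ and $E^u$. Their Wronskian is constant:
\begin{equation}\label{eq:wronskian}
J^u(t)^*\,D(\varphi^tv)\,J^s(t)=D(v).
\end{equation}
It follows that the open set $O$ is invariant. It is also preserved by $\iota$, as $D(-v)=D(v)$. For $v\in O$, the positive definite tensor $Q=(J^u)^*DJ^u$ has inverse $(J^u)^{-1}J^sD(v)^{-1}$ by \eqref{eq:wronskian}. Differentiating, we get
\begin{equation}\label{eq:Q}
(Q^{-1})'=-\big((J^u)^*J^u\big)^{-1},\qquad Q'=(J^u)^*D^2J^u.
\end{equation}

We say that $v\in O$ is \emph{recurrent} if its image in $SM$ is both positively and negatively recurrent, and \emph{periodic} if this image is periodic. Recurrent vectors are dense in $O$ by the Poincar\'e recurrence theorem. For such a vector there are \emph{return maps}
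\[
g_k=\gamma_k\circ\varphi^{t_k},\qquad\gamma_k\in\Gamma,\quad t_k\to+\infty,\quad g_k(v)\to v.
\]
Since $-v$ is recurrent too, the next lemma has a counterpart for $H^u(v)$.

\begin{lemma}\label{lem:rec}
Let $v\in O$ be recurrent.
\begin{enumerate}
\item The linear maps $dg_k|_{E^s_v}$ and $(dg_k|_{E^u_v})^{-1}$ tend to $0$.
\item The maps $g_k$ converge to the constant $v$, uniformly on compact subsets of $H^s(v)$. In particular, any invariant open set containing $v$ contains $H^s(v)$.
\item The map $p\colon H^s(v)\to\A_{b_v}$ is a diffeomorphism, and $\eta$ is injective on $H^s(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Since $Q^{-1}>0$, equation \eqref{eq:Q} gives $\int_0^\infty\|(J^u)^{-1}\|^2dt<\infty$. As $U$ is bounded, $\log\|(J^u)^{-1}\|$ is Lipschitz, and therefore $J^u(t)^{-1}\to0$. The endomorphisms $D(\varphi^{t_k}v)^{-1}$ are bounded, so $J^s(t_k)\to0$ by \eqref{eq:wronskian}.

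2. Let $N$ be a neighborhood of $v$ on which both $p$ and $(\beta,\eta)$ are diffeomorphisms onto their images. Let $C\subset H^s(v)$ be a compact connected set containing $v$. The map induced by $g_k$ on the fiber $\A_{b_v}$ is affine, and its linear part tends to $0$. Hence $p(g_kC)$ converges to $p(v)$. For large $k$ we have $g_k(v)\in N$ and $p(g_kC)\subset p(N)$, so $g_kC\subset N$ by uniqueness of lifts under a local diffeomorphism. Thus $g_kC$ converges to $v$.

3. If $w,w'\in H^s(v)$ have the same image by $p$, or by $\eta$, so do $g_k(w)$ and $g_k(w')$. These two vectors have the same image by $\beta$ and eventually lie in $N$, so $w=w'$. Finally, let $\alpha\in\A_{b_v}$. For large $k$ we have $g_k\alpha=p(u)$ with $u\in N$, and then $\alpha=p(g_k^{-1}u)$.
\end{proof}

\begin{lemma}\label{lem:periodic}
Periodic vectors are dense in $O$.
\end{lemma}

\begin{proof}
First, $(\beta,\eta)$ is injective on $O$. Otherwise two disjoint open subsets of $O$ would have the same image, and a recurrent vector in one of them would contradict Lemma \ref{lem:rec}.3. Two vectors of $O$ with the same image by $(\xi,\eta)$ therefore lie on the same orbit of the flow.

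Let $v$ be recurrent, and let $B^+$ and $B^-$ be small closed balls of $\partial$ centered at $\xi(v)$ and $\eta(v)$. The ball $B^-$ is the image by $\eta$ of a disc of $H^s(v)$, so $\gamma_kB^-$ converges to $\eta(v)$. Likewise, for large $k$, the ball $B^+$ is the image by $\xi$ of a disc of $H^u(g_kv)$, which contains $g_k(v)$ and lies in a fixed small neighborhood of $v$. In the coordinates $p\circ\iota$, the map $g_k^{-1}$ is affine on this disc, with linear part tending to $0$. As in Lemma \ref{lem:rec}.2, the images of these discs converge to $v$, so $\gamma_k^{-1}B^+$ converges to $\xi(v)$.

By Brouwer's theorem, $\gamma_k$ has for large $k$ fixed points $\xi_k\to\xi(v)$ and $\eta_k\to\eta(v)$. Choose $w_k\to v$ with $\xi(w_k)=\xi_k$ and $\eta(w_k)=\eta_k$. Then $\gamma_kw_k$ lies on the orbit of $w_k$. Since geodesics are minimizing and $t_k\to\infty$, we have $\gamma_k\neq1$ for large $k$. Hence $w_k$ is periodic.
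\end{proof}

A periodic vector $v\in O$ is fixed by some $g=\gamma\circ\varphi^\ell$ with $\ell>0$. Lemma \ref{lem:rec} applied to $g_k=g^k$ shows that the eigenvalues of $d_vg$ have modulus less than $1$ on $E^s_v$, and greater than $1$ on $E^u_v$.

\subsection{The Cartan connection}\label{sec:cartan}

On $O$ we have $T(SX)=E^s\oplus E^u\oplus\R Z$. A \emph{Killing field} is a local vector field on $O$ preserving $\theta$, $E^s$ and $E^u$. The field $Z$ is a Killing field which commutes with all the others, and $\iota$ sends Killing fields to Killing fields.

The \emph{Kanai connection} \cite{Ka,BFL} is the unique connection on $O$ for which $Z$, $E^s$, $E^u$ and $d\theta$ are parallel, and such that
\[
\nabla_{Y^s}Y^u=[Y^s,Y^u]^u,\qquad\nabla_{Y^u}Y^s=[Y^u,Y^s]^s,\qquad\nabla_ZY=[Z,Y],
\]
where the superscripts denote components in the splitting. Let $\hat O\to O$ be the principal $\mathrm{GL}(m,\R)$-bundle of frames made of $Z$, a basis of $E^s$, and the basis of $E^u$ dual to it for $d\theta$. The soldering form and the connection form define a Cartan connection on $\hat O$, whose infinitesimal automorphisms are exactly the Killing fields. In particular, the germs of Killing fields at $v$ form a finite-dimensional Lie algebra $\fg_v$, and a Killing field on a connected open set is determined by any one of its germs.

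Let $\Phi\colon\hat O\to W$ be the map given by the Cartan curvature and its derivatives up to some order. It is equivariant for an algebraic representation of $\mathrm{GL}(m,\R)$ on the vector space $W$, and it is invariant under $\Gamma$ and the flow. We will use the two standard ingredients of Gromov's open-dense theorem (see \cite{Gro}, and \cite{Me,Pe} for Cartan geometries).
\begin{enumerate}
\item[(F)] \emph{Frobenius theorem.} If the order is large enough, there is a dense open subset of $O$ above which every vector of $\ker d\Phi$ is the value of a Killing field, acting on $\hat O$.
\item[(R)] \emph{Rosenlicht's theorem.} The space $W$ is a finite union of $\mathrm{GL}(m,\R)$-invariant locally closed submanifolds $W_j$. On each of them there is a smooth invariant map $\psi_j$, with values in a manifold, such that $\ker d\psi_j$ is everywhere the tangent space to the orbit.
\end{enumerate}

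\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}

\subsection{Local homogeneity}

Let $O'$ be the set of $v\in O$ such that the values at $v$ of the elements of $\fg_v$ span $T_v(SX)$. It is open, invariant, and preserved by $\iota$. Flows of Killing fields carry a point of $O'$ to all nearby points. Therefore $\dim\fg_v$ is locally constant on $O'$, and the Killing fields form a locally constant sheaf there.

\begin{lemma}\label{lem:homogeneous}
The set $O'$ is dense in $O$.
\end{lemma}

\begin{proof}
Let $O_j$ be the interior of the projection of $\Phi^{-1}(W_j)$ to $O$. These projections are locally closed and cover $O$, so the invariant open sets $O_j$ have dense union. The map $\psi_j\circ\Phi$ descends to a smooth map $\psi$ on $O_j$, invariant under $\Gamma$ and the flow.

We differentiate $\psi$ at recurrent points, as in \cite[\S4.1]{FMV}. If $v\in O_j$ is recurrent and $e\in E^s_v$, then $d\psi(e)=d\psi(dg_k(e))\to0$. Reversing time, $d\psi$ also vanishes on $E^u_v$. By density, $d\psi$ vanishes on the contact distribution, and hence $d\psi=0$.

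By (R), the image of $d\Phi$ above $O_j$ is thus equal to the image of the vertical space of $\hat O$. This means that $\ker d\Phi$ projects onto $T(SX)$, and (F) concludes the proof.
\end{proof}

By Lemma \ref{lem:rec}, both horospheres of a recurrent vector of $O'$ lie in $O'$. Let $\Omega=\xi(O')$, a $\Gamma$-invariant open subset of $\partial$, and let $\B'=\beta(O')$ be its preimage in $\B$.

\begin{lemma}\label{lem:sheaf}
There is a locally constant, $\Gamma$-invariant sheaf $\fG$ of transitive Lie algebras of vector fields on $\B'$, commuting with $\one$, such that for every $v\in O'$ the elements of $\fg_v$ are exactly the lifts of the elements of $\fG_{b_v}$.
\end{lemma}

\begin{proof}
By paragraph \ref{sec:affine}, $\fg_v$ projects isomorphically to a transitive Lie algebra $\bar\fg_v$ of germs at $b_v$. We only need to show that $\bar\fg_v=\bar\fg_{v'}$ when $v,v'\in O'$ have the same image $b$ by $\beta$. The algebra $\bar\fg_w$ is locally constant as $w$ moves in $H^s(v)\cap O'$. This settles the case where $v$ is recurrent, since $H^s(v)$ is then contained in $O'$, and is connected.

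In general, represent $\bar\fg_v$ and $\bar\fg_{v'}$ on a small neighborhood of $b$. By the recurrent case, they have the same germs at a dense set of points. A transitive finite-dimensional Lie algebra of vector fields is analytic in suitable coordinates. There is thus an integer $k$ such that, in both algebras, a field is determined by its $k$-jet at $b$, and hence by its $k$-jet at any nearby point. The $(k+1)$-jets of the two algebras then form two smooth subbundles of the jet bundle near $b$. They agree on a dense set, so they are equal. In this subbundle the $(k+1)$-jet is a smooth linear function of the $k$-jet. Along any path, the $k$-jets of the fields of both algebras therefore solve the same linear differential equation, with the same set of initial conditions at $b$. Hence $\bar\fg_v=\bar\fg_{v'}$.
\end{proof}

The fields of $\fG$ project to $\Omega$, where they act transitively. We will use several times the following consequence of Lemma \ref{lem:rec}.3. Let $v\in O'$ be recurrent, let $w\in H^s(v)$, and let $Y\in\fg_w$ satisfy $Y(w)\in E^s$. Then $\bar Y$ vanishes at $b_v$. Its lift extends $Y$ to a Killing field along all of $H^s(v)$, tangent to it. In the global coordinates $p$, this field is the restriction to $\A_{b_v}$ of the linear field on $T^*_{b_v}\B$ dual to the linearization of $\bar Y$. In particular:
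\begin{equation}\label{eq:complete}
Y\text{ is complete on }H^s(v).
\end{equation}
Applying the flip, the same holds on $H^u(v)$ for Killing fields whose value lies in $E^u$.

\subsection{The Lie algebra of Killing fields}

Let $v\in O'$ be periodic, fixed by $g=\gamma\circ\varphi^\ell$ with $\ell>0$. Then $g$ induces an automorphism of $\fg=\fg_v$. Let $\fg^a$ be the sum of its real generalized eigenspaces for the eigenvalues of modulus $e^a$. This is a Lie algebra grading of $\fg$. Since the evaluation at $v$ is surjective and equivariant,
\begin{equation}\label{eq:grading}
\fg^{<0}(v)=E^s_v,\qquad\fg^0(v)=\R Z(v),\qquad\fg^{>0}(v)=E^u_v.
\end{equation}

\begin{prop}\label{prop:semisimple}
For every $v\in O'$, the Lie algebra $\fg_v/\R Z$ is semisimple.
\end{prop}

\begin{proof}
By Lemma \ref{lem:periodic} we may assume that $v$ is periodic. Suppose that the radical of $\fg/\R Z$ is not zero, and let $\fa\subset\fg$ be the preimage of the last non-zero term of its derived series. Then $\fa$ is a graded ideal, $\fa\neq\R Z$ and $[\fa,\fa]\subset\R Z$. We will construct two curves of functions in $\B$ whose difference grows at least linearly, although each one grows logarithmically.

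\emph{Step 1: choice of two Killing fields.} By \eqref{eq:grading}, $\fa(v)$ is the sum of its intersections with $E^s$, $\R Z$ and $E^u$. Flows of Killing fields preserve $\fa$, so the same holds at all points near $v$. If $\fa(v)=\R Z(v)$, then for the same reason every element of $\fa$ has the form $fZ$. Since it preserves $\theta$, the function $f$ is constant, contradicting $\fa\neq\R Z$. Replacing $v$ by $-v$ if necessary, there is thus $Y_0\in\fa$ with $0\neq Y_0(v)\in E^u_v$.

The function $\theta(Y_0)$ has differential $-d\theta(Y_0,\cdot)$, which is not zero on $E^s_v$. The images by $\eta$ of the periodic vectors of $O'$ are dense near $\eta(v)$, and $\eta$ is a local diffeomorphism on $H^s(v)$. We can therefore choose $w_1\in H^s(v)$, close to $v$, such that
\[
\kappa:=\theta(Y_0)(w_1)\neq0
\]
and such that $H^u(w_1)$ contains a periodic vector of $O'$. Choose $Y_1\in\fa$ whose value at $w_1$ is the $E^u$-component of $Y_0(w_1)$. Put $w_0=v$ and $b=b_{w_0}=b_{w_1}$. Evaluating at $w_1$ and projecting by $\beta$, we get
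\begin{equation}\label{eq:kappa}
\bar Y_0(b)-\bar Y_1(b)=\kappa\one.
\end{equation}

\emph{Step 2: logarithmic growth.} Let $i\in\{0,1\}$. By \eqref{eq:complete}, the orbit $w_i(s)$ of $w_i$ under $Y_i$ is defined for all $s$, and stays in $H^u(w_i)$. The projection of $Y_i$ by $\beta\circ\iota$ vanishes at $b_{-w_i}$. The tangent space of $\B$ at that point is a quotient of $\fg$, on which the linearization of this projection is induced, up to sign, by $\ad Y_i$. Since $(\ad Y_i)^3=0$, the curve $w_i(s)$ is polynomial in the affine coordinates $p\circ\iota$.

Let $h=\gamma'\circ\varphi^{\ell'}$, with $\ell'>0$, fix a periodic vector of $H^u(w_i)$. In the same coordinates $h^{-1}$ is an affine contraction of $H^u(w_i)$. There is thus a compact set $C\subset H^u(w_i)$ such that $w_i(s)\in h^k(C)$ for some positive integer $k=O(\log s)$. Fix $o\in X$. For any vector $u$ we have
\[
d(o,\pi h(u))\leq d(o,\pi u)+\ell'+d(o,\gamma'o).
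\]
Hence $d(o,\pi w_i(s))=O(\log s)$, and \eqref{eq:lip} gives
\begin{equation}\label{eq:log}
b_{w_i(s)}(o)=O(\log s)\quad\text{as }s\to+\infty.
\end{equation}

\emph{Step 3: linear growth.} We work on the universal cover of the component of $\B'$ containing $b$, where the elements of $\fg$ define global vector fields. The curve $b_{w_i(s)}$ lifts to the integral curve $b_i(s)$ of $\bar Y_i$ through a fixed lift of $b$. The field $V=\bar Y_0-\bar Y_1-\kappa\one$ vanishes at this point by \eqref{eq:kappa}, and $[\bar Y_1,V]=c\one$ for a constant $c$. As the flow of $\bar Y_1$ preserves $\one$, it follows that $V(b_1(s))=cs\one$. Consequently $b_1(s)+\kappa s+cs^2/2$ is an integral curve of $\bar Y_0$, and
\[
b_{w_0(s)}=b_{w_1(s)}+\kappa s+\tfrac{c}{2}s^2.
\]
Since $\kappa\neq0$, this contradicts \eqref{eq:log}.
\end{proof}

By Levi's theorem, $\fg_v=\fs_v\oplus\R Z$, where $\fs_v=[\fg_v,\fg_v]$ is semisimple.

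\begin{cor}\label{cor:parabolic}
Let $v\in O'$.
\begin{enumerate}
\item The stabilizer of $\xi(v)$ in $\fs_v$ is a parabolic subalgebra.
\item There is a Killing field vanishing at $v$, whose linearization has real eigenvalues of one strict sign on $E^s_v$, and of the opposite sign on $E^u_v$.
\end{enumerate}
\end{cor}

\begin{proof}
By local homogeneity we may assume that $v$ is periodic. The grading of $\fs_v$ defines a derivation, which is inner: there is $H\in\fs_v^0$ with $\ad H=a$ on $\fs_v^a$ for all $a$. Hence $\fs_v^{\leq0}$ is parabolic. By \eqref{eq:grading} it is contained in the stabilizer of $\xi(v)$, which proves the first claim. For the second, subtract from $H$ the multiple of $Z$ having the same value at $v$, and use \eqref{eq:grading} again.
\end{proof}

\subsection{Completeness of the structure at infinity}

Let $\Omega_0$ be a connected component of $\Omega$, and let $q\colon\tilde\Omega\to\Omega_0$ be its universal cover. The sheaf $[\fG,\fG]$ gives a semisimple Lie algebra $\fs$ of vector fields on the $\R$-bundle $\tilde\B=q^*\B$, which acts transitively on $\tilde\Omega$. Let $G$ be the connected adjoint group of $\fs$. For $y\in\tilde\Omega$, let $\delta(y)\subset\fs$ be the stabilizer of $y$. These subalgebras are parabolic and conjugate under $G$. Their conjugacy class is a compact flag manifold $\F=G/P$. Since parabolic subalgebras are self-normalizing,
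\[
\delta\colon\tilde\Omega\to\F
\]
is an $\fs$-equivariant local diffeomorphism.

\begin{lemma}\label{lem:covering}
The map $\delta$ is a covering.
\end{lemma}

\begin{proof}
Let $\tilde O=\{(w,y)\in O'\times\tilde\Omega\mid\xi(w)=q(y)\}$. The projection $\tilde O\to\tilde\Omega$ is open and surjective. Its fiber through $(w,y)$ is connected when $w$ is recurrent, being a whole leaf of the horospherical structure. The fibers are thus connected above a dense set. It follows that $\tilde O$ is connected, since the images of two complementary non-empty open subsets would overlap in a non-empty open set.

The algebra $\fs\oplus\R Z$ acts transitively on $\tilde O$ by lifts. Let $\delta'(w,y)$ be the subalgebra of the elements of $\fs$ whose value at $(w,y)$ lies in $E^u\oplus\R Z$. Recall that $\delta(y)$ has the same description with $E^s$ in place of $E^u$. The pair $(\delta,\delta')$ is $\fs$-equivariant and flow-invariant. It therefore takes its values in a single orbit $G\cdot(\fp,\fq)$, and $\fp+\fq=\fs$. We take for $P$ the normalizer of $\fp$.

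Choose a complement of $\fp\cap\fq$ in $\fq$, and a ball $B$ around $0$ in it such that $Y\mapsto\exp(Y)\fp$ is a diffeomorphism from $B$ to a neighborhood $\mathcal V$ of $\fp$ in $\F$. Suppose that $w$ is recurrent and that the pair at $(w,y)$ is $a\cdot(\fp,\fq)$, with $a\in G$. Up to multiples of $Z$, the elements of $\Ad(a)\fq$ are tangent to $H^u(w)$, where they are complete by \eqref{eq:complete}. Their integral curves through $y$ in $\tilde\Omega$ are thus defined for all time. The time-one maps of the elements of $\Ad(a)B$ then provide a continuous section of $\delta$ over $a\mathcal V$, passing through $y$.

It remains to make the size of $a\mathcal V$ uniform. Let $K$ be a maximal compact subgroup of $G$, so that $G=KP^0$, and give $\F$ a Riemannian metric. By compactness there are $r>0$ and a neighborhood $\mathcal K$ of $K$ in $G$ such that, for $a\in\mathcal K$, the set $a\mathcal V$ contains the ball of radius $r$ centered at $a\fp$.

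Let $(w,y)\in\tilde O$ with $w$ recurrent, and write its pair as $ku\cdot(\fp,\fq)$, with $k\in K$ and $u\in P^0$. The element $ku^{-1}k^{-1}$ is a product of exponentials of elements of $\delta(y)=k\fp$. Up to multiples of $Z$, these are complete on $H^s(w)$ by \eqref{eq:complete}. Hence there is $w'\in H^s(w)$ such that the pair at $(w',y)$ is $k\cdot(\fp,\fq)$. Arbitrarily close to $(w',y)$, there are then points $(w'',y'')$ with $w''$ recurrent and with pair in $\mathcal K\cdot(\fp,\fq)$.

We conclude that for a dense set of points $y''\in\tilde\Omega$, there is a section of $\delta$ through $y''$ over the ball of radius $r$ centered at $\delta(y'')$. For the pulled-back metric, all closed balls of radius $r/2$ in $\tilde\Omega$ are therefore compact. This metric is complete, so the local isometry $\delta$ is a covering.
\end{proof}

The fundamental group of $\F$ may be infinite, so this does not yet show that $\Omega_0$ is compact. We use the Riemannian metric once more.

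\begin{prop}\label{prop:all}
We have $\Omega=\partial$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:covering}, the fields of $\fs$ are complete on $\tilde\Omega$. They are then complete on $\tilde\B$, because they commute with $\R$. The universal cover $\tilde G$ of $G$ thus acts on the bundle $\tilde\B$, transitively on its base.

Let $v\in O'$ be periodic with $\xi(v)\in\Omega_0$, and let $y\in q^{-1}(\xi(v))$. We claim that
\begin{equation}\label{eq:fiber}
\delta(y')=\delta(y)\quad\Longrightarrow\quad q(y')=q(y).
\end{equation}
Let $g=\gamma\circ\varphi^\ell$ fix $v$, with $\ell>0$. It acts on $\B$ by $b\mapsto\gamma b+\ell$, and fixes $b_v$. It therefore lifts to an automorphism $\tilde g$ of $\tilde\B$, which fixes pointwise the line above $y$. The automorphism of $\fs$ induced by $\tilde g$ preserves $\delta(y)$.

Let $\tilde P\subset\tilde G$ be the connected subgroup with Lie algebra $\delta(y)$. The stabilizer of $\delta(y)$ in $\mathrm{Aut}(\fs)$ is a real algebraic group with identity component $\Ad(\tilde P)$. After replacing $g$ by a power, there is thus $a\in\tilde P$ such that $a^{-1}\tilde g$ commutes with $\tilde G$. Since $a^{-1}\tilde g$ fixes $y$, it acts trivially on $\tilde\Omega$, and it acts on $\tilde\B$ by the addition of a constant.

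The group $\tilde P$ fixes $y$ and $y'$. It acts on the lines above them by translations, through two homomorphisms $\chi,\chi'\colon\tilde P\to\R$. Write $y'=\nu y$ with $\nu\in\tilde G$. Then $\nu$ normalizes $\delta(y)$, and $\chi'(\cdot)=\chi(\nu^{-1}\cdot\nu)$. Now $\Ad(\nu)$ belongs to the normalizer of $\delta(y)\otimes\mathbb C$ in the complex adjoint group. This is a complex parabolic subgroup, so it is connected, and it acts trivially on the abelianization of its Lie algebra. Hence $\chi'=\chi$, and $\tilde g$ also fixes pointwise the line above $y'$.

Any function $b'\in\B$ above $q(y')$ therefore satisfies $\gamma b'+\ell=b'$. As $\gamma^{-1}c_v(0)=c_v(\ell)$, we get
\[
b'(c_v(\ell))=b'(c_v(0))-\ell.
\]
Since $|\nabla b'|=1$, this forces $\nabla b'=-c_v'$ along $c_v([0,\ell])$. Thus $q(y')=\xi(v)$, which proves \eqref{eq:fiber}.

By Lemma \ref{lem:periodic}, the points $y$ considered above are dense in $\tilde\Omega$. By \eqref{eq:fiber} and continuity, $q$ is invariant under every deck transformation of the universal covering $\delta$. So $\Omega_0$ is a continuous image of $\F$, and is compact. Being open in the connected manifold $\partial$, it is equal to $\partial$.
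\end{proof}

\subsection{Uniform hyperbolicity}

\begin{prop}\label{prop:anosov}
We have $O=SX$, and the geodesic flow of $M$ is Anosov with stable and unstable distributions $E^s$ and $E^u$.
\end{prop}

\begin{proof}
Let $z$ be in the closure of $O$, which is also that of $O'$. By Proposition \ref{prop:all}, the sheaf $\fG$ is defined near $b_z$, and the functions $b_v$ with $v\in O'$ recurrent are dense in $\B$. The flow of a small element of $\fG$ therefore sends $b_z$ to such a $b_v$. By Lemma \ref{lem:rec}, its cotangent lift sends $p(z)$ to $p(v')$ for some $v'\in H^s(v)\subset O'$. We obtain in this way a diffeomorphism $f$ from a neighborhood of $z$ to a neighborhood of $v'$ in $O'$, which preserves $\theta$, $E^s$ and the sheaf of lifts of $\fG$.

Let $w\in O'$ be close to $z$, and let $Y\in\fg_w$ be given by Corollary \ref{cor:parabolic}.2. Then $E^u_w$ is the only complement of $E^s_w$ in $\ker\theta_w$ which is invariant under the linearization of $Y$. By Lemma \ref{lem:sheaf}, $f_*Y$ is a Killing field, so its linearization preserves $E^u_{f(w)}$. It follows that $df(E^u_w)=E^u_{f(w)}$. By continuity $df(E^u_z)=E^u_{v'}$, and so $E^u_z$ is transverse to $E^s_z$. Thus $D(z)$ is an invertible limit of positive definite endomorphisms, and $z\in O$. Since $SX$ is connected, $O=SX$.

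By compactness of $SM$ we now have $\varepsilon I\leq D\leq\varepsilon^{-1}I$ for some $\varepsilon>0$. Equation \eqref{eq:Q} gives $Q'\geq\varepsilon Q$, so $E^u$ is uniformly exponentially expanded. Applying the flip, $E^s$ is uniformly exponentially contracted.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:general}]
Suppose first that $n=2$. By \cite{GR}, a closed orientable surface whose unit tangent bundle has a $C^3$ codimension one foliation with flow-invariant leaves has constant nonpositive curvature. We apply this to an orientable finite cover of $M$. The curvature is not zero, since the flow is Anosov.

Suppose now that $n\geq3$. We use the following two results.
\begin{itemize}
\item \cite[Th\'eor\`eme 1]{BFL}. Let $Z$ generate a contact Anosov flow with smooth stable and unstable distributions on a closed manifold. Then there is a smooth closed one-form $\alpha$, with $1+\alpha(Z)>0$, such that the flow of $Z/(1+\alpha(Z))$ is, up to finite covers, smoothly conjugate to the geodesic flow of a closed locally symmetric space $M_0$ of negative curvature.
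\item \cite[Th\'eor\`eme 1.3]{BCG}. A closed Riemannian manifold whose geodesic flow is $C^1$-conjugate to that of such a space $M_0$, of dimension at least $3$, is isometric to $M_0$.
\end{itemize}
As $n\geq3$, we have $\pi_1(SM)=\pi_1(M)$, and likewise for $M_0$. We may therefore replace $M$ and $M_0$ by finite covers and assume that the conjugacy is defined on $SM$ itself.

It remains to remove the time change, by the usual flip argument. On $SM_0$, the logarithm of the unstable Jacobian of a periodic orbit is a fixed multiple $h_0>0$ of its period. For a periodic orbit $c$ of $(\varphi^t)$ of period $\ell$, this logarithm is thus $h_0(\ell+\int_c\alpha)$. The orbit of the reversed geodesic has the same period. It also has the same unstable Jacobian, because $d\theta$ puts $E^s$ and $E^u$ in duality. Its homology class is opposite to that of $c$. Hence $\int_c\alpha=0$.

Every non-trivial free homotopy class of $M$ contains a closed geodesic, so $\alpha=du$ for a smooth function $u$. The diffeomorphism $v\mapsto\varphi^{u(v)}(v)$ then conjugates the flow of $Z/(1+\alpha(Z))$ to $(\varphi^t)$. The geodesic flows of $M$ and $M_0$ are smoothly conjugate, and $M$ is isometric to $M_0$.
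\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:rank}}

By the rank rigidity theorem, due to Ballmann \cite{Ba} and Burns--Spatzier \cite{BS} in nonpositive curvature and to Watkins \cite{Wat} without focal points, $X$ is either a non-trivial Riemannian product, or an irreducible symmetric space of non-compact type and of rank at least $2$.

For an arbitrary vector $v\in T_xX$, define $S(v)=\lim J_T'(0)$ as an endomorphism of all of $T_xX$, using Jacobi tensors along $c_v$ which are not restricted to be orthogonal. This extends the previous definition, with $S(v)v=0$ and $S(\lambda v)=\lambda S(v)$ for $\lambda\geq0$. By hypothesis, the function $\tau=\tr S$ is smooth outside the zero section. Since there are no focal points, $S\leq0$.

In the symmetric case, the restriction of $\tau$ to the tangent space of a maximal flat is $-\sum m_\rho|\rho|$, where $\rho$ runs over the positive roots and $m_\rho>0$ are their multiplicities. This function is not differentiable at the points of a wall. As the rank is at least $2$, the walls contain non-zero vectors, and this case is impossible.

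If $X=X_1\times X_2$, then $S(v_1,v_2)=S_1(v_1)\oplus S_2(v_2)$ and $\tau(v_1,v_2)=\tau_1(v_1)+\tau_2(v_2)$. Fixing $v_2\neq0$, we see that on each tangent space of $X_1$ the function $\tau_1$ is differentiable at $0$. Being positively homogeneous, it is linear, and being nonpositive, it is zero. Hence $S_1=0$, and in the same way $S_2=0$. The Riccati equation $S'+S^2+R_v=0$ now shows that $X$ is flat. \qed

\end{document}
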